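\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\bi}{\mathbf i}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{The Smale--Hirsch principle for singular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57R45; 58K30; 57R42}
\keywords{Regular homotopy, $h$-principle, contact equivalence, fold, cusp}

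\begin{abstract}
Let $\cO$ be a non-empty open set of jets of maps $\R^n\to\R^p$ that is invariant under contact equivalence. We prove that maps whose jets lie in $\cO$ satisfy the full parametric and relative $h$-principle if and only if $n<p$ or $\cO$ contains all cusps. In these cases the regular homotopy classes of such maps of a closed manifold, and the weak homotopy type of the space they form, are given by sections of a jet bundle. For general $\cO$, Ando had proved the existence part. The converse uses a sheaf-theoretic obstruction to regular homotopy.
\end{abstract}

\maketitle

\section{Introduction}

Smale \cite{Sm} and Hirsch \cite{Hi} showed that immersions of positive codimension are classified up to regular homotopy by the homotopy class of their differential. Juh\'asz \cite{Ju} studied the same problem for maps $M^n\to\R^{2n-1}$ with cross-caps. He proved that for $n\neq3$ the number of cross-caps, if it is not zero, is a complete invariant. This number can change under a homotopy of jets. It is an invariant of maps because births of cross-caps are forbidden, although a birth is contact equivalent to a cross-cap. This leaves the general question of what happens when the permitted singularities are closed under contact equivalence. For which such classes does the theorem of Smale and Hirsch remain true?

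Several cases are known. Feit \cite{Fe} treated maps whose rank is bounded below. Du Plessis \cite{dP1,dP2,dP3} treated the extensible classes, which reduce to Gromov's theorem on open manifolds \cite{Gr}; for $n<p$ they include the classes given by a bound on the Boardman symbol. Vassiliev \cite{Va}, in homology, and Kupers \cite{Ku}, in homotopy, treated classes whose complement has codimension at least $n+2$. The basic example is that of generalized Morse functions \cite{Ig,EM2}. For an arbitrary contact class, Ando \cite{An1,An2}, building on Eliashberg \cite{El}, proved the \emph{existence} part of the principle, assuming that $n<p$, or that $p\ge2$ and all folds are permitted. There are also versions up to cobordism \cite{An3,Sa}. These general results do not decide when two given maps are regularly homotopic.

We answer the question for all contact classes in all dimensions (Theorem \ref{thm:main}). If $n<p$ the principle always holds. If $n\ge p$ it holds as soon as all cusps are permitted. The forbidden set may then have codimension as small as $n-p+3$. No type of cusp can be left out, and in particular Ando's theorem does not extend to a classification under his hypotheses (Theorem \ref{thm:fail}).

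\subsection{Preliminary definitions}

Manifolds, maps and sections are smooth. Let $J^r(n,p)$ be the space of $r$-jets of germs $(\R^n,0)\to(\R^p,0)$, where $n,p\ge1$ and $r\ge3$. A jet is \emph{regular} if it has rank $\min(n,p)$, and \emph{singular} otherwise.

\begin{defn}
Two jets $z,z'$ are \emph{contact equivalent} if $z'=A\cdot(z\circ\varphi)$, where $\varphi$ is a local diffeomorphism of $(\R^n,0)$ and $A$ is a germ of a map $\R^n\to GL(p,\R)$. A \emph{contact class} is a non-empty open set $\cO\subset J^r(n,p)$ that is a union of equivalence classes. A map $M^n\to N^p$ is an \emph{$\cO$-map} if its jet at every point, read in local coordinates, lies in $\cO$. A \emph{regular homotopy} is a path in the space $L_\cO(M,N)$ of $\cO$-maps.
\end{defn}

Every contact class contains the regular jets. We may increase $r$ at will, replacing $\cO$ by its preimage.

\begin{defn}
Let $n\ge p$ and $m=n-p+1$. Use coordinates $(u,x)\in\R^{p-1}\times\R^m$, and let $Q_i$ denote a non-degenerate quadratic form of index $i$. A jet is a \emph{fold of index $i$}, respectively a \emph{cusp of index $s$}, if it is contact equivalent to
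$$(u,\,Q_i(x_1,\dots,x_m)),\qquad\text{respectively}\qquad(u,\,x_1^3+Q_s(x_2,\dots,x_m)).$$
\end{defn}

Folds of indices $i$ and $m-i$ are the same, and so are cusps of indices $s$ and $m-1-s$. Whitney cusps, lips and beaks are all cusps in this sense. A contact class that contains the cusps of index $s$ contains the folds of indices $s$ and $s+1$.

\begin{defn}
A \emph{family} is a submersion $\pi\colon B\to P$ of manifolds without boundary, with $n$-dimensional fibres. Let $J^r_\pi(B,N)\to B$ be the bundle of $r$-jets of maps from the fibres to $N^p$. A \emph{formal $\cO$-map} is a section of this bundle with values in $\cO$. A section is \emph{holonomic} on an open set if it is the fibrewise jet $j^rf$ of a map $f$ there.

We say that $\cO$ \emph{satisfies the $h$-principle} if, for all $\pi$ and $N$, every formal $\cO$-map that is holonomic outside a compact set can be joined to a holonomic one by a compactly supported homotopy of formal $\cO$-maps.
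\end{defn}

Since closed sets may be removed from $B$, this includes the relative version. Let $\Gamma_\cO(M,N)$ be the space of formal $\cO$-maps on a single manifold $M$. If $M$ is closed, the $h$-principle for $B=M\times\inte D^k$ shows that
\begin{equation}\label{eq:jet}
j^r\colon L_\cO(M,N)\longrightarrow\Gamma_\cO(M,N)
\end{equation}
is a weak homotopy equivalence.

\subsection{The classification theorem}

\begin{thm}\label{thm:main}
A contact class $\cO\subset J^r(n,p)$ satisfies the $h$-principle if and only if either $n<p$, or $n\ge p$ and $\cO$ contains all cusps.

In these cases \eqref{eq:jet} is a weak homotopy equivalence for every closed $M^n$ and every $N^p$. In particular, two $\cO$-maps $M\to N$ are regularly homotopic if and only if their jets are homotopic through formal $\cO$-maps.
\end{thm}

\begin{thm}\label{thm:fail}
Let $n\ge p\ge2$, and suppose that $\cO$ contains all folds but not all cusps. Then for every submersion $f_0\colon M^n\to N^p$ of closed connected manifolds there is an $\cO$-map $f_1$ that is not regularly homotopic to $f_0$, although $j^rf_0$ and $j^rf_1$ are homotopic through formal $\cO$-maps.
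\end{thm}

\section{Known results used in the proof of Theorem \ref{thm:main}}

\subsection{Holonomic approximation and two $h$-principles}

A \emph{fibred chart} is one in which $\pi$ is the projection $\R^n\times\R^d\to\R^d$. The first result is the parametric holonomic approximation theorem \cite[Theorem 3.1.2]{EM3}.

\begin{thm}\label{thm:HA}
Let $\sigma$ be a section of $J^r_\pi(B,N)$ that is holonomic near a closed set $A$. Let $Z$ be a compact subset of the hyperplane $\{x_1=0\}$ in a fibred chart, where $x_1$ is a fibre coordinate. Then there are a diffeomorphism $\Phi$ of $B$ with $\pi\circ\Phi=\pi$ and a section $\sigma'$ that is holonomic near $\Phi(Z)$. They can be chosen arbitrarily $C^0$-close to the identity and to $\sigma$, and equal to them near $A$ and outside a given neighbourhood of $Z$.
\end{thm}

\begin{thm}\label{thm:known}
The following classes satisfy the $h$-principle:
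\begin{itemize}
\item[(a)] the regular jets, if $n<p$ \cite{Sm,Hi,EM3};
\item[(b)] the regular jets, folds and cusps, if $p=1$ \cite{Ig,EM2}, \cite[Corollary C]{Ku}.
\end{itemize}
\end{thm}

\begin{rem}
These results are usually stated for families parametrized by a cube, relative to the boundary. In (b) the boundary condition may depend on the parameter, because the sheaf in question is flexible \cite[Section 3]{Ku}. The passage to the form above is standard, see \cite{Gr}. One works in one fibred chart at a time, divides it into small product cubes, and uses induction over their faces. In Theorem \ref{thm:known}, faces of positive codimension in the fibre direction are covered by Gromov's theorem on open invariant relations.
\end{rem}

\subsection{Wrinkles and folds}

Let $n\ge p$ and $d=\dim P$. A \emph{wrinkle} is the restriction of the map
\begin{equation}\label{eq:wr}
(y,z,x)\longmapsto\bigl(y,\ z^3+3(|y|^2-1)z+Q_s(x)\bigr),\qquad (y,z,x)\in\R^{d+p-1}\times\R\times\R^{n-p},
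\end{equation}
to a neighbourhood of the disc $\{x=0,\ |y|^2+z^2\le1\}$. It is fibred over the first $d$ coordinates of $y$. Its \emph{regularized differential} is obtained by replacing the entry $3(z^2+|y|^2-1)$ of the fibrewise differential by a function that is positive on $\{x=0\}$ and agrees with that entry outside a small compact neighbourhood of the disc. It is surjective. The following is the fibred wrinkling theorem of Eliashberg and Mishachev \cite{EM1}.

\begin{thm}\label{thm:wr}
Let $\sigma$ be a section of $J^1_\pi(B,N)$ that consists of surjective jets and is holonomic outside a compact set. Then there is a map $f\colon B\to N$ such that $(\pi,f)$ is fibrewise equivalent to a wrinkle on each of finitely many disjoint open sets and is a submersion elsewhere, and such that $\sigma$ is joined to the regularized differential of $f$ by a compactly supported homotopy of surjective jets.
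\end{thm}

The next result is a case of \cite[Theorem 1.1]{An2}. We need it only for Theorem \ref{thm:fail}.

\begin{thm}\label{thm:Ando}
Let $n\ge p\ge2$, let $M,N$ be connected, and let $\mathcal F$ be the class of regular jets and folds. A formal $\mathcal F$-map $M\to N$ that is holonomic near a closed set is homotopic to a holonomic one, relative to a neighbourhood of that set.
\end{thm}

\subsection{Boardman symbols}

For a proper ideal $\mathfrak a\subset\R[[x_1,\dots,x_n]]$, let $\rk\mathfrak a$ be the dimension of the space of linear parts of its elements. Given a germ $h\colon(\R^n,0)\to(\R^p,0)$, let $\mathfrak a_1$ be generated by its components. Obtain $\mathfrak a_{j+1}$ from $\mathfrak a_j$ by adding the minors of size $\rk\mathfrak a_j+1$ of the Jacobian matrix of the generators. Put $i_j=n-\rk\mathfrak a_j$. The \emph{symbol} $\bi=(i_1,\dots,i_r)$ depends only on the $r$-jet of $h$. We order symbols lexicographically. For the following facts see \cite{Bo,Ma2} and \cite[Section 2]{An2}.

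\begin{lem}\label{lem:B}
The symbol is a contact invariant, and $h(x)$ and $(u,h(x))$ have the same symbol. The jets of symbol at most $\bi$ form an open set. The singular jets with $i_r>0$ form a semialgebraic set of codimension at least $r$.
\end{lem}

We also use Tougeron's theorem \cite[Theorem 5.1]{Wa}: all germs have finite contact codimension outside a closed semialgebraic subset of $J^r(n,p)$, whose codimension tends to infinity with $r$. If $n\ge p$, the zero set of a germ of finite contact codimension contains no singular point other than the origin.

\section{Proof of Theorem \ref{thm:main}}

\subsection{Outline}

Sections \ref{s:setup}--\ref{s:fold} prove that the condition is sufficient. As in Ando's work, we use induction over Boardman symbols and the fact that the kernel is transverse to a stratum whose symbol ends in zero. As in \cite{EM4}, we first make a section holonomic near its singular set and treat the regular part last. With parameters, the difficulty is that the singular set of a formal map can lie in any position with respect to the fibres. We avoid this by cutting the problem into small pieces. In each piece we push the worst singularities out into the surrounding region, where a genuine map is already given.

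Sections \ref{s:low}--\ref{s:nec} prove necessity. If one cusp is missing, the singularities fall into two kinds that cannot meet. We show that a subsheaf of the cohomology of the fibres keeps the two kinds apart throughout any regular homotopy that starts from a submersion. This prevents a cancelling pair of folds from appearing. A related phenomenon for $n=p$ is the distinction between taut and soft fold maps in \cite{EM5}.

\subsection{Setup}\label{s:setup}

\begin{lem}\label{lem:walls}
Let $\sigma$ be a section of $J^r_\pi(B,N)$ that is holonomic near a closed set $A$. Let $K\subset B$ be compact and let $\mathcal U$ be an open cover of $B$. Then there are
\begin{itemize}
\item compact sets $D_1,\dots,D_l$, each lying in a member of $\mathcal U$, whose interiors cover $K$;
\item a section $\sigma'$ that is holonomic near $\bigcup\partial D_i$, arbitrarily $C^0$-close to $\sigma$, and equal to $\sigma$ near $A$ and outside a given neighbourhood of $K$.
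\end{itemize}
\end{lem}

\begin{proof}
Cover $K$ by the interiors of finitely many small simplices, each linear in a fibred chart, with facets transverse to the fibres. Each facet lies in a hyperplane $\{x_1=0\}$ of some fibred chart, and this remains true after applying a fibre-preserving diffeomorphism. Apply Theorem \ref{thm:HA} to the facets one after another. After each step, move all the simplices by $\Phi$ and add the facet just treated to $A$. If the diffeomorphisms are small enough, the final simplices are the required sets $D_i$.
\end{proof}

Until the end of Section \ref{s:fold}, suppose that $n<p$ or that $\cO$ contains all cusps. Call a formal $\cO$-map \emph{solvable} if a compactly supported homotopy of formal $\cO$-maps makes it holonomic. Let $\sigma$ be holonomic outside a compact set $C\subset B$. We must show that it is solvable.

We may assume $r>\dim B$, because the projections between jet spaces have affine fibres. Let $Z$ be the closure of the set of singular jets with $i_r>0$. It is contact invariant and has codimension greater than $\dim B$. Take a compact neighbourhood $C_1$ of $C$. By jet transversality, a small perturbation of the underlying map in $B\setminus C$ makes $\sigma$ avoid $Z$ near $\partial C_1$. A small perturbation of the section inside $C_1$ then makes it avoid $Z$ on $C_1$. Replace $B$ by $\inte C_1$.

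Let $\cO_\bi$ be the set of jets in $\cO\setminus Z$ of symbol at most $\bi$. It is open and contact invariant. There are finitely many symbols, so it suffices to prove the following by induction on $\bi$.

\begin{prop}\label{prop:ind}
For every family and every $N$, a formal $\cO_\bi$-map that is holonomic outside a compact set is solvable.
\end{prop}

The least symbol is that of the regular jets. For $n<p$ this case is Theorem \ref{thm:known}(a). For $n\ge p$, apply Theorem \ref{thm:wr} to the $1$-jet part of $\sigma$. In the coordinates \eqref{eq:wr}, deform $j^rf$ by changing the first $z$-derivative linearly to its regularized value, keeping all other coefficients. In the displacements $(z',x')$, the last component of each jet that occurs is
$$az'+bz'^2+z'^3+\ell(x')+Q_s(x'),$$
with $\ell$ linear. So the jet is regular, a fold or a cusp. The end of this deformation is joined to $\sigma$ through regular $r$-jets, since regularity depends only on the $1$-jet. This starts the induction.

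For the inductive step we localize. Apply Lemma \ref{lem:walls} with $K$ a compact neighbourhood of $C$ and $A=B\setminus\inte K$. The new section is holonomic outside a compact set $C'\subset K$ that misses every $\partial D_i$. Hence $C'$ is the disjoint union of the compact sets $(C'\cap D_i)\setminus\bigcup_{j<i}D_j$. They have disjoint open neighbourhoods, which can be treated separately. Taking $\mathcal U$ fine and $\sigma'$ close to $\sigma$, we may therefore assume the following:

\smallskip
\emph{$B$ is open in $\R^n\times\R^d$, $N=\R^p$, and $\sigma=(y,w)\colon B\to\R^p\times J^r(n,p)$, where $w$ takes values in a neighbourhood, which we are free to choose, of a single jet $z\in\cO_\bi$.}
\smallskip

If $z$ has symbol less than $\bi$, the inductive hypothesis applies. So let $z$ be singular of symbol $\bi$.

\subsection{Reduced jets}\label{s:red}

Split the source as $\R^\rho\times\R^k$, with coordinates $(u,x)$, and the target as $\R^\rho\times\R^q$. Consider the jets $w=(w',w'')$ for which $\partial w'/\partial u$ is invertible. Since $(w',x)$ is the jet of a coordinate system, there is a unique expression
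$$w''=\eta(x)+\zeta(w',x),\qquad\zeta(0,x)=0.$$
We call $\eta\in J^r(k,q)$ the \emph{reduced jet} of $w$. The components $(w',\eta,\zeta)$ are independent coordinates on this set of jets, and $\zeta$ ranges over a vector space. The jet $w$ is contact equivalent to $(u,\eta(x))$. Thus the symbol of $w$, and whether it belongs to a given contact class, depend only on $\eta$.

Take $\rho=\rk z$, and order the coordinates so that this construction applies near $z$. The reduced jet $z_0$ of $z$ has zero linear part. On $U=B\setminus C$ we have $\sigma=j^r(g,h)$, where $g\colon U\to\R^\rho$ and $h\colon U\to\R^q$. The map $(g,\pi)$ is a submersion. We call its fibres the \emph{leaves}; the functions $x$ are local coordinates on them.

\begin{note}
For a map $h_1$ from an open subset of $U$ to $\R^q$, let $\eta[h_1](b)$ be the $r$-jet at $b$ of $h_1-h_1(b)$ along the leaf, in the coordinates $x$.
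\end{note}

The section $j^r(g,h_1)$ has the same component $w'$ as $\sigma$, and its reduced jet is $\eta[h_1]$. We write $\eta\colon B\to J^r(k,q)$ for the reduced jet of $\sigma$, so that $\eta=\eta[h]$ on $U$.

\subsection{Pushing singularities into the holonomic region}\label{s:push}

Suppose that $n<p$ or that $z$ is not a fold. Then either $q\ge2$, or $q=1$ and the Hessian of $z_0$ is degenerate.

\begin{lem}\label{lem:eq}
There are arbitrarily small neighbourhoods $V$ of $z_0$ in $J^r(k,q)$ with a diffeomorphism $(\phi,\psi)\colon V\to V_1\times V_2$ onto a product of open balls, where $V_1\subset\R^k$ is centred at $0$, and a point $\psi_0\in V_2$, such that:
\begin{itemize}
\item[(a)] every jet of symbol $\bi$ in $V$ has $\phi=0$ and $\psi\ne\psi_0$;
\item[(b)] if the jet $j^r_xh$ of a map $h$, without its constant term, lies in $V$, then the derivative of $x\mapsto\phi(j^r_xh)$ differs from the identity by less than $1/2$ in norm.
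\end{itemize}
\end{lem}

\begin{proof}
Form the generators of $\mathfrak a_r$ by taking iterated minors of the sizes dictated by $\bi$. Apart from the components of $h$, they are universal polynomials in the derivatives of $h$ of orders $1,\dots,r-1$. They vanish on every jet of symbol $\bi$. Since $i_r=0$ and $z_0$ has zero linear part, we can choose $k$ of these polynomials, $\phi=(\phi_1,\dots,\phi_k)$, so that $x\mapsto\phi(j^r_xz_0)$ has invertible derivative at $0$. After a linear change of $\phi$, this derivative is the identity. It depends continuously on the $r$-jet, which gives (b). It also follows that $\phi$ is a submersion at $z_0$, so we can complete it to a chart $(\phi,\psi)$.

A jet of symbol $\bi$ has zero linear part, which imposes $kq$ conditions. If $q=1$ it also has degenerate Hessian. In either case these jets lie in an algebraic set of codimension greater than $k$. So some point $(0,\psi_0)$ of the slice $\{\phi=0\}$ has a different symbol. This gives (a).
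\end{proof}

Choose $V$ so small that every jet with reduced jet in $V$ lies in $\cO_\bi$. We may assume that $\eta(B)\subset V$. By (b),
$$W=\{b\in U:\phi(\eta(b))=0\}$$
is a submanifold of codimension $k$ transverse to the leaves.

Let $\beta\colon B\to[0,1]$ be compactly supported and equal to $1$ on $C$. Obtain $\sigma_1$ from $\sigma$ by changing only the reduced jet, to
$$\eta_1=\bigl(\phi\circ\eta,\ (1-\beta)\,\psi\circ\eta+\beta\psi_0\bigr).$$
Let $\Sigma\subset B$ be the set where $\sigma_1$ has symbol $\bi$. It is closed in $B$. By (a) it misses $C$ and lies in $W$. We now make $\sigma_1$ holonomic near $\Sigma$ without creating further points of symbol $\bi$.

Let $W_0$ be a relatively compact open neighbourhood in $W$ of the compact set $\Sigma\cap\supp\beta$. For $a\in W_0$ and $v\in\R^k$ with $|v|<\varepsilon$, write $(a,v)$ for the nearby point on the leaf of $a$ with $x=x(a)+v$. For small $\varepsilon$ this parametrizes an open set $W_\varepsilon\subset U$. Regarding jets as polynomials, define on $W_\varepsilon$
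$$h_1(a,v)=h(a,v)+\bigl(\eta_1(a)-\eta(a)\bigr)(v).$$
Then $\eta[h_1]=\eta_1$ on $W_0$. Decrease $\varepsilon$ so that $\eta[h_1]$ takes values in $V$. Let $\chi\colon B\to[0,1]$ have compact support in $W_\varepsilon$ and equal $1$ near $\Sigma\cap\supp\beta$. Put
$$\sigma_2=(1-\chi)\,\sigma_1+\chi\,j^r(g,h_1).$$
The convex combination is taken in the coordinates $(y,\phi,\psi,\zeta)$; the two sections have the same $w'$. The straight-line homotopies from $\sigma$ to $\sigma_1$ to $\sigma_2$ have compact support and stay in $\cO_\bi$.

Both $\phi\circ\eta_1=\phi\circ\eta[h]$ and $\phi\circ\eta[h_1]$ vanish on $W_0$. By (b), the value of each at $(a,v)$ has scalar product at least $|v|^2/2$ with $v$. Hence in $W_\varepsilon$ the $\phi$-coordinate of $\sigma_2$ vanishes only on $W_0$. There $\sigma_2$ and $\sigma_1$ have the same reduced jet. By (a), the set where $\sigma_2$ has symbol $\bi$ is still $\Sigma$.

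Near $\Sigma\cap\supp\beta$ we have $\sigma_2=j^r(g,h_1)$. Near any other point of $\Sigma$ we have $\sigma_1=j^r(g,h)$, and either $\chi=0$ or $h_1=h$. So $\sigma_2$ is holonomic near all of $\Sigma$. Its restriction to $B\setminus\Sigma$ is therefore holonomic outside a compact subset of $B\setminus\Sigma$, and has symbols less than $\bi$. By the inductive hypothesis it is solvable, and hence so is $\sigma$.

\subsection{Folds}\label{s:fold}

Now let $z$ be a fold, so that $k=m$ and $q=1$. We may assume that the quadratic part of $\eta$ is non-degenerate everywhere. Choose compact sets with $C\subset\inte C_1$ and $C_1\subset\inte C_2$. By a compactly supported deformation of the linear part of $\eta$, make that part a non-zero constant on $C_2$. Only regular jets and folds occur.

The pair $(h,\eta)$ is now a formal function on the family of leaves $(g,\pi)\colon U\to\R^{\rho+d}$. It is regular on $C_2\setminus C$, and holonomic outside a compact subset of $B$. Apply Lemma \ref{lem:walls} to its restriction to $\inte C_2\setminus C$, with $K=\partial C_1$ and $A=\emptyset$. Put $D=C_1\cup\bigcup D_i$. Since $\partial D\subset\bigcup\partial D_i$, the perturbed formal function is holonomic near $\partial D$, and $\eta$ is still regular on $D$.

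Theorem \ref{thm:known}(b) now applies to the family of leaves in $B\setminus D$. It deforms our formal function, through regular jets, folds and cusps, to one that equals $(h_1,\eta[h_1])$ near $B\setminus\inte D$. Here $h_1=h$ outside a compact set.

Lift these deformations to $\sigma$, keeping the first $\rho$ components of $y$, as well as $w'$ and $\zeta$, fixed. The lift stays in $\cO$, because $\cO$ contains all cusps. Finally, deform $\zeta$ linearly, with compact support, so that near $B\setminus\inte D$ it becomes the $\zeta$-coordinate of $j^r(g,h_1)$. The resulting section is holonomic outside a compact subset of $\inte D$ and regular on $D$. It is solvable by the first step of the induction.

This completes the proof of Proposition \ref{prop:ind}, and of sufficiency in Theorem \ref{thm:main}.

\subsection{Low and high singularities}\label{s:low}

From here to the end of Section \ref{s:nec}, let $n\ge p$, and suppose that $\cO$ does not contain the cusps of index $s$. We may assume $0\le s\le(m-1)/2$.

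Let $z\in\cO$ be singular of rank $p-\kappa$. Its kernel $K$ has dimension $m-1+\kappa$. For a non-zero covector $\xi$ that annihilates the image of $dz$, let $\nu_+(\xi)$ and $\nu_-(\xi)$ be the numbers of positive and negative squares of the Hessian of $\xi\circ z$ on $K$.

\begin{defn}
The jet $z$ is \emph{high} if $\nu_-(\xi)\ge s+\kappa$ for every $\xi$. It is \emph{low} if $\kappa=1$ and $\nu_+(\xi)\ge m-s$ for some $\xi$.
\end{defn}

\begin{lem}\label{lem:dich}
Every singular jet in $\cO$ is either high or low, and not both. The low jets form a closed subset of $\cO$.
\end{lem}

\begin{proof}
We claim that each $\xi$ satisfies
\begin{equation}\label{eq:alt}
\nu_-(\xi)\ge s+\kappa\qquad\text{or}\qquad\nu_+(\xi)\ge m-s+\kappa-1.
\end{equation}
Suppose not. Restriction to a suitable hyperplane lowers each non-zero index of inertia of a quadratic form by one. Doing this $\kappa-1$ times gives an $m$-dimensional subspace $K'\subset K$ on which $\nu_-\le s$ and $\nu_+\le m-1-s$. Perturb $dz$ so that its kernel is $K'$ and its image is $\ker\xi$. The reduced jet is then a function on $K'$ with the restricted Hessian. Perturb this Hessian to have exactly $s$ negative and $m-1-s$ positive squares, and make the cubic term non-zero on its null line. We obtain a cusp of index $s$ arbitrarily close to $z$. This contradicts the openness of $\cO$ and proves the claim.

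The two conditions in \eqref{eq:alt} are open in $\xi$ and exclude each other. If $\kappa\ge2$, the covectors $\xi$ form a connected set, so one condition holds for all of them. The second cannot hold for both $\xi$ and $-\xi$, because $2(m-s+\kappa-1)>\dim K$. So $z$ is high. If $\kappa=1$, the dichotomy follows directly from \eqref{eq:alt}.

Finally, let low jets converge to $z\in\cO$. After passing to a subsequence, their kernels converge to an $m$-dimensional subspace $K'\subset K$, and their unit covectors converge to some $\xi$. The limiting Hessian has at most $s$ negative squares on $K'$, so $\nu_-(\xi)\le s+\kappa-1$. Hence $z$ is not high.
\end{proof}

\begin{cor}\label{cor:def}
Let $s=0$. Let $f_t$, for $t$ in an interval, be a regular homotopy whose singular points stay in a compact set. If some $f_t$ has no fold of index $0$, then none has.
\end{cor}

\begin{proof}
For $s=0$ the low jets are the folds of index $0$. The set of times at which they occur is closed by Lemma \ref{lem:dich}, and open because folds are stable.
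\end{proof}

\subsection{The obstruction}\label{s:obs}

Let $\Delta\subset\R^n$ be a large closed ball, and put
$$g_s(u,x)=\bigl(u,\ x_1^3-3x_1+Q_s(x_2,\dots,x_m)\bigr).$$
This map has a cancelling pair of folds, of indices $s$ and $s+1$. Let $M$ and $N$ be closed manifolds. Using charts, regard a neighbourhood of $\Delta$ as a subset of $M$ and $\R^p$ as a subset of $N$.

\begin{prop}\label{prop:obs}
An $\cO$-map $f_1\colon M\to N$ that equals $g_s$ on $\Delta$ is not regularly homotopic to a submersion.
\end{prop}

For $s=0$ this follows from Corollary \ref{cor:def}. Let $s\ge1$, and suppose that $f_t$ is a regular homotopy with $f_0$ a submersion. Extend it to an open interval around $[0,1]$. Using Tougeron's theorem and analytic approximation, we may assume that $F(x,t)=(f_t(x),t)$ is real analytic and that each of its fibres contains finitely many singular points. After this perturbation, $f_1|\Delta$ is $C^\infty$-close to $g_s$.

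We use sheaf cohomology with $\Z_2$ coefficients. Let $\cH=R^sF_*\Z_2$. Since $F$ is proper, the stalk of $\cH$ at $y$ is $H^s(F^{-1}(y))$.

\begin{defn}
A sheaf of vector spaces is \emph{rigid} if every section over a connected open set that has zero germ at one point is zero. It is \emph{of finite type} if every point has a neighbourhood over which finitely many sections span all the stalks. A subsheaf $\cE$ of $\cH$ over an open set is \emph{separating} if $\cE$ is of finite type and $\cH/\cE$ is rigid.
\end{defn}

A rigid sheaf of finite type is locally constant. In particular, if $\cE$ and $\cE'$ are separating, the image of $\cE$ in $\cH/\cE'$ is locally constant. So over a connected open set, a separating subsheaf is determined by one stalk.

The zero subsheaf is separating near $N\times\{0\}$, where $F$ is a fibre bundle. We will continue it to $t=1$.

\smallskip
\emph{The local picture.} Fix a point $(y_0,t_0)$ and an analytic chart of $N$ centred at $y_0$. Choose small disjoint neighbourhoods of the singular points $a$ of the fibre over it, as follows. If $a$ is high, take a closed coordinate ball in which, for $t$ near $t_0$, all singular points are high. If $a$ is low, the Morse lemma with parameters gives linear coordinates $(u,c)$ on the chart and analytic source coordinates in which
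\begin{equation}\label{eq:low}
F(u,x',x'',t)=\bigl(u,\ h(u,t,x')+|x''|^2,\ t\bigr),\qquad x'\in\R^s,\quad x''\in\R^{m-s}.
\end{equation}
In this case take the neighbourhood given by $x'\in D$, where $D\subset\R^s$ is a small closed ball. By the local conic structure of analytic sets, we may assume that the fibre is transverse to the boundaries of these neighbourhoods and meets each neighbourhood in a cone.

Next choose a small open ball $Y$ about $y_0$, and then a small open interval $I$ about $t_0$. Let $X=F^{-1}(Y\times I)$. Let $T_a$ be the part of $X$ in the neighbourhood of $a$, and let $L_a$ be its boundary in $X$. Write $T_{a,S}=T_a\cap F^{-1}(S)$. Then:
\begin{itemize}
\item[(i)] on $X\setminus\bigcup\inte T_a$, and on its boundary $\bigcup L_a$, the map $F$ is a trivial bundle;
\item[(ii)] $T_{a,Y\times I'}$ is acyclic for every non-empty open interval $I'\subset I$.
\end{itemize}
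Property (i) is Ehresmann's theorem. For (ii), the analytic function $|f_{t_0}|^2$ has no small positive critical values. So at time $t_0$ the tubes over all small balls have the same cohomology, which by continuity is that of the cone. Moreover, $f_t$ stays transverse to $\partial Y$ for $t$ near $t_0$, so $T_a$ is a trivial bundle over $I$.

Let $\cV_a=R^s(F|T_a)_*\Z_2$. Let $\theta\colon H^s(X)\to\cH$ be the restriction map from the constant sheaf on $Y\times I$. Let $G_{a,y}$ be the image of the composition
$$H^{s-1}(T_{a,y})\longrightarrow H^{s-1}(L_a\cap F^{-1}(y))\cong H^{s-1}(L_a)\longrightarrow H^s(X),$$
where the last map is the Mayer--Vietoris coboundary. Compare the Mayer--Vietoris sequences of $X$ and $F^{-1}(y)$, both cut along $\bigcup L_a$. By (i) and (ii) we obtain
\begin{equation}\label{eq:MV}
\im\theta=\ker\Bigl(\cH\to\bigoplus_a\cV_a\Bigr),\qquad\ker\theta_y=\sum_aG_{a,y}.
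\end{equation}

\begin{lem}\label{lem:tube}
Let $I'\subset I$ be a non-empty open interval. For each $a$:
\begin{itemize}
\item[(a)] $\cV_a$ is rigid and has no non-zero section over $Y\times I'$;
\item[(b)] there is $y'\in Y\times I'$ such that $G_{a,y}\subset G_{a,y'}$ for all $y\in Y\times I$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Suppose that $a$ is high.} Let $S\subset Y\times I$ be open and convex, and let $y\in S$. Choose a proper function $\mu\colon S\to[0,\infty)$ whose only critical point is a zero at $y$. Consider a critical point of $\mu\circ F$ in $T_{a,S}$ with positive value. There $d\mu$ annihilates the image of $dF$. Its $N$-component $\xi$ is non-zero, because $t$ is a submersion. On $\ker dF=\ker df_t$, the Hessian of $\mu\circ F$ is that of $\xi\circ f_t$, so it has at least $s+1$ negative squares. By (i), the restriction of $\mu\circ F$ to $L_a$ has no critical point with positive value.

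Perturbing to a Morse function, we see that $T_{a,S}$ is obtained from each regular sublevel set $\{\mu\circ F\le\varepsilon\}$, $\varepsilon>0$, by attaching cells of dimension at least $s+1$. Letting $\varepsilon\to0$, we find that
$$H^j(T_{a,S})\to H^j(T_{a,y})$$
is bijective for $j<s$ and injective for $j=s$. Taking $S=Y\times I$ shows that the fibres $T_{a,y}$ are non-empty and have no reduced cohomology below degree $s$. Hence $G_{a,y}=0$, which gives (b). The Leray spectral sequence now identifies the sections of $\cV_a$ over any open convex $S$ with $H^s(T_{a,S})$. The injectivity above gives rigidity, and (ii) gives the rest of (a).

\emph{Suppose that $a$ is low.} For $y=(u,c,t)$, put
$$\Omega_y=\{x'\in D:h(u,t,x')\le c\},\qquad\Omega^\circ_y=\{x'\in D:h(u,t,x')<c\}.$$
By \eqref{eq:low}, the projection $x'\colon T_{a,y}\to\Omega_y$ has a continuous section whose complement is $\Omega^\circ_y\times\R^{m-1-s}$. So
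\begin{equation}\label{eq:Om}
H^j(T_{a,y})\cong H^j(\Omega_y)\oplus H_c^{\,j-(m-1-s)}(\Omega_y^\circ).
\end{equation}
Since $I$ is small, there is a point $y'=(0,c,t)\in Y\times I'$ with $c<h(0,t,0)$. Then $0\notin\Omega_{y'}$.

We have $H^s(\Omega_y)=0$, because $\Omega_y$ is a compact subset of $\R^s$. Also $m-1-s\ge s$. By \eqref{eq:Om}, the stalk of $\cV_a$ at $y$ can thus be non-zero only if $\Omega_y^\circ$ has a compact component, that is, if $\Omega_y^\circ=D$. This condition defines an open set over which $F|T_a$ is a fibre bundle. So the support of a local section of $\cV_a$ is both open and closed, and $\cV_a$ is rigid. Its stalk at $y'$ is zero. This proves (a).

By \eqref{eq:Om}, every class in $H^{s-1}(T_{a,y})$ comes from $\Omega_y$, so its restriction to $L_a$ comes from $\Omega_y\cap\partial D$. By transversality, $0$ is a regular value of $h(0,t_0,\cdot)|\partial D$. Hence the condition $\partial D\subset\Omega_y$ holds either for all $y\in Y\times I$ or for none. If it holds for none, then $\widetilde H^{s-1}(\Omega_y\cap\partial D)=0$, and all $G_{a,y}$ vanish. If it holds for all, each $G_{a,y}$ lies in the image of
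$$H^{s-1}(\partial D)\to H^{s-1}(L_a)\to H^s(X).$$
This image equals $G_{a,y'}$, because $\Omega_{y'}$ retracts radially onto $\partial D$. This proves (b).
\end{proof}

\begin{lem}\label{lem:ext}
Every separating subsheaf $\cE$ over $Y\times I'$ extends to a separating subsheaf over $Y\times I$.
\end{lem}

\begin{proof}
The image of $\cE$ in $\bigoplus\cV_a$ is rigid and of finite type. It is therefore constant on the convex set $Y\times I'$, and it vanishes by Lemma \ref{lem:tube}(a). By \eqref{eq:MV}, $\cE\subset\im\theta$.

Since $\cH/\cE$ is rigid, the subspace $G=\theta_y^{-1}(\cE_y)$ of $H^s(X)$ does not depend on $y\in Y\times I'$. It contains $\ker\theta_y$ for these $y$. By \eqref{eq:MV} and Lemma \ref{lem:tube}(b), it contains $\ker\theta_y$ for all $y\in Y\times I$. The subsheaf $\theta(G)$ is of finite type and extends $\cE$. We have an exact sequence
$$0\to H^s(X)/G\to\cH/\theta(G)\to\bigoplus_a\cV_a.$$
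The outer sheaves are rigid, and hence so is the middle one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obs}]
Given $t_0\in[0,1]$, cover $N$ by finitely many balls $Y$ as above, and let $I_0$ be the intersection of their intervals. By Lemma \ref{lem:ext}, a separating subsheaf over $N\times I'$, with $I'\subset I_0$, extends over each $Y\times I_0$. The extensions agree on overlaps, since every component of an overlap meets $N\times I'$. Finitely many such intervals $I_0$ cover $[0,1]$. Starting from the zero subsheaf, we therefore obtain a separating subsheaf $\cE$ near $N\times\{1\}$.

Let $c$ be the last coordinate of the chart in which $g_s$ is defined. Let $\ell_-$ and $\ell_+$ be the segments $-3\le c\le0$ and $0\le c\le3$ of the line $u=0$. The part of $\Delta$ that $f_1$ maps to this line is an $m$-manifold. On it, $c\circ f_1$ has a critical point of index $s$ with value near $-2$ and one of index $s+1$ with value near $2$. Let $D_-^{m-s}$ be the ascending disc of the first and $D_+^{s+1}$ the descending disc of the second, both ending at the level $c=0$. Their boundaries meet transversally in a single point of that level. This holds for $g_s$, and so it holds for $f_1$.

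The Thom class of $D_-$ gives a class $\tau\in H^s(f_1^{-1}(\ell_-))$, and thus a section of $\cH$ along $\ell_-$. This section vanishes at $c=-3$. As $\cH/\cE$ is rigid, its value $\tau_0$ at $c=0$ lies in $\cE$. As $\cE$ is of finite type, $\tau_0$ can be continued in finitely many steps to a section of $\cE$ along $\ell_+$. By the Leray spectral sequence over an interval, this section comes from a class in $H^s(f_1^{-1}(\ell_+))$. That class takes the value $1$ on $\partial D_+$, although $\partial D_+$ bounds the disc $D_+\subset f_1^{-1}(\ell_+)$. This is a contradiction.
\end{proof}

\subsection{Necessity, and the proof of Theorem \ref{thm:fail}}\label{s:nec}

Suppose that $\cO$ satisfies the $h$-principle although some cusp is missing. We distinguish three cases.

\smallskip
\emph{Case 1: the cusp of index $0$ is missing.} Take $s=0$. On the family $\inte D^n\times\R\to\R$, start from the jet of the coordinate projection $D^n\to\R^p$. Subtract $3\beta$ from the last coordinate of the underlying map, without changing any derivative. Here $\beta$ has compact support and equals $1$ near $(0,0)$.

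Apply the $h$-principle in the complement of $(0,0)$. We get $\cO$-maps $f_t$ that equal the projection outside a compact subset of the family, and the last coordinate of $f_0(0)$ is $-3$. So the last coordinate of $f_0$ has an interior minimum. This singular point is not high. By Lemma \ref{lem:dich} it is a fold of index $0$, which contradicts Corollary \ref{cor:def}.

\smallskip
\emph{Case 2: the cusp of index $0$ is permitted, but some fold is missing.} The missing fold has an index $i$ with $2\le i\le m/2$. As $m\ge i+2$, the wedge of $S^1$ with the $(i-2)$-fold suspension of $\R P^2$ embeds in $\R^m$. Let $S$ be the boundary of a smooth regular neighbourhood of it. It is connected, and by the Mayer--Vietoris sequence $H_{i-1}(S;\Z)$ contains $\Z_2$.

The neighbourhood has Euler characteristic zero, so the Gauss map of $S$ is null-homotopic. Place $S$ in a chart of the torus $T^m$. Then the differential of a defining function $\varphi$ of $S$ extends to a nowhere zero $1$-form on $T^m$. Hence the jet of $(u,\varphi)$ near $\{0\}\times S$ extends to a formal submersion $T^{p-1}\times T^m\to\R^p$. The $h$-principle gives an $\cO$-map that equals $(u,\varphi)$ near $\{0\}\times S$.

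After a small perturbation this map is generic, and some regular fibre has a component diffeomorphic to $S$. A generic ray from the corresponding regular value meets only fold values, and meets them transversally. Its preimage $W$ is a compact $m$-manifold bounded by that fibre, with a Morse function that has no critical point of index $i$ or $m-i$. So neither $W$ nor $(W,\partial W)$ needs an $i$-cell. Thus $H_{i-1}(W;\Z)$ is torsion free and $H_{i-1}(\partial W;\Z)$ injects into it. This is a contradiction.

\smallskip
\emph{Case 3: all folds are permitted.} Let $f_0\colon M\to N$ be a submersion of closed connected manifolds, for example $T^n\to T^p$. The class $\mathcal F$ of regular jets and folds is connected, since its complement has codimension at least two. So $j^rf_0$ and $j^rg_s$ are homotopic as formal $\mathcal F$-maps over a ball slightly larger than $\Delta$. Cutting off, we get a homotopy of formal $\mathcal F$-maps on $M$ from $j^rf_0$ to a section $\sigma_1$ that equals $j^rg_s$ near $\Delta$.

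Run this homotopy forwards and then backwards, keeping it constant near $t=1$ and for $t$ near and outside the ends of $[0,2]$. Apply the $h$-principle to $(M\times(0,2))\setminus(\Delta\times\{1\})$. We obtain a regular homotopy from $f_0$ to a map that equals $g_s$ on $\Delta$. This contradicts Proposition \ref{prop:obs}, and Theorem \ref{thm:main} is proved. \qed

\begin{proof}[Proof of Theorem \ref{thm:fail}]
Apply Theorem \ref{thm:Ando} to the section $\sigma_1$ of Case 3. It gives an $\mathcal F$-map $f_1$ that equals $g_s$ on $\Delta$ and whose jet is homotopic to $j^rf_0$ through formal $\mathcal F$-maps. By Proposition \ref{prop:obs}, $f_1$ is not regularly homotopic to $f_0$.
\end{proof}

\subsection{Applications}

The \emph{multiplicity} of a germ $f\colon(\R^n,0)\to(\R^p,0)$ is the dimension of $\R[[x]]/(f_1,\dots,f_p)$. For $n\le p$, the germs of multiplicity at most $k\ge1$ form a contact class. For $k=1$ these are the immersions. If $n=p$, the cusps are the germs of multiplicity three. Theorem \ref{thm:main} therefore gives the following.

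\begin{cor}
Maps of multiplicity at most $k$ satisfy the $h$-principle for every $k\ge1$ if $n<p$. If $n=p$, they satisfy it exactly when $k\ge3$.
\end{cor}

Smale's classification of immersed spheres extends to every contact class.

\begin{cor}
Let $p\ge n+2$. The regular homotopy classes of $\cO$-maps $S^n\to\R^p$ are in bijection with $\pi_n(\cO)$.
\end{cor}

\begin{proof}
The regular jets form a simply connected set whose complement has codimension at least three. So $\cO$ is simply connected. The bundle over $S^n$ with fibre $\R^p\times\cO$ has a section, given by the standard embedding. Its sections are then classified by their difference class in $\pi_n(\cO)$.
\end{proof}

Finally, let $\cO^+\subset J^r(n+1,p+1)$ consist of the jets that are contact equivalent to $(t,z(x))$ for some $z\in\cO$. This is a contact class \cite[Lemma 5.2]{An3}. Contact equivalence of $r$-jets is detected by their truncated local algebras \cite{Ma1}, so $(t,z(x))\in\cO^+$ implies $z\in\cO$. Two $\cO$-maps $f_0,f_1\colon M\to N$ are \emph{concordant} if there is an $\cO^+$-map $G\colon M\times[0,1]\to N\times[0,1]$ that equals $f_i\times\mathrm{id}$ near $M\times\{i\}$, for $i=0,1$. It need not preserve levels.

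\begin{cor}
Let $M^n$ be closed and $p\ge n+2$. For every contact class $\cO$, concordant $\cO$-maps $M^n\to N^p$ are regularly homotopic.
\end{cor}

\begin{proof}
Regard $G$ as a map to $N\times\R$. Since $n+1<p$, we may assume that $dG(\partial_t)$ is nowhere zero, and it is then homotopic to $\partial_t$ through nowhere zero fields, relative to the ends. So some automorphism of $G^*T(N\times\R)$, equal to the identity near the ends, takes $dG(\partial_t)$ to $\partial_t$. Apply it to $j^rG$, using exponential coordinates for product metrics.

The resulting jets lie in $\cO^+$, and their $\R$-component has $t$-derivative $1$. Form their reduced jets as in Section \ref{s:red}, with $u=t$. These give a path of formal $\cO$-maps from $j^rf_0$ to $j^rf_1$. Now apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
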